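\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\pole}{\operatorname{pole}}

\begin{document}

\title{A Stable Form of the Nash Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\tableofcontents

\section{Introduction}

Call a closed manifold {\it rational} if it is diffeomorphic to $X(\R)$ for
a smooth projective variety $X$ which is birational to $\p^n$ over $\R$. The
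Nash conjecture \cite{Nash52}, in its smooth projective form, predicted that
every closed connected manifold is rational. Koll\'ar's series
\cite{KolII, KolIII, KolIV} shows that very few orientable 3--manifolds are.

The purpose of this paper is to prove that the conjecture becomes true after
taking connected sums with a few standard manifolds. This holds for all
3--manifolds and for a large class of 4--manifolds.

\begin{thm}\label{main.thm}
Let $M$ be a closed connected smooth manifold.
\begin{enumerate}
\item If $\dim M=3$, then $M\ \#\ k(S^1\times \R\p^2)$ is rational for every
sufficiently large $k$.
\item If $\dim M=4$ and the orientation cover of $M$ has trivial first
integral homology, then
$$
M\ \#\ a\R\p^4\ \#\ b\C\p^2\ \#\ c(S^1\times \R\p^3)
$$
is rational for some $a,b,c\geq 0$.
\end{enumerate}
\end{thm}

The second part applies to every 4--manifold with perfect fundamental group,
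in particular to every homology 4--sphere. Section 6 gives further summands
of rational manifolds: hyperbolic 4--manifolds and, in every dimension,
orientable aspherical manifolds of positive simplicial volume.

\begin{say}[Earlier work]\label{history}{\ }

Comessatti \cite{Com14} proved that an orientable surface of genus at least
2 is not rational. By \cite{Kol98}, only finitely many hyperbolic
3--manifolds can be summands of an orientable rational 3--manifold. So no
orientable manifold can replace $S^1\times\R\p^2$ in (\ref{main.thm}.1).
The analysis in \cite{KolII} also covers many nonorientable manifolds, but it
assumes that there is no 2--sided $\R\p^2$. Theorem (\ref{main.thm}.1) shows
that without this assumption the summands are arbitrary. In every dimension
at least 3, Viterbo and Eliashberg proved that a hyperbolic manifold is not
rational; see \cite{Kha02}.

Several weaker forms of the conjecture are true. Benedetti and Marin
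\cite{BM92} connected every closed connected 3--manifold to $S^3$ by
differentiable blow ups and blow downs, and they constructed singular rational
models. Mikhalkin \cite{Mik97} extended the first of these results to all
dimensions. Koll\'ar \cite{Kol02} constructed smooth rational models of all
3--manifolds which are compact complex manifolds, but not projective. The
idea of approximating a knot by a rational curve and changing its normal
bundle at nonreal points is taken from \cite{Kol02}.
\end{say}

\begin{say}[First reduction step]\label{red.say}{\ }

Let $\gamma$ be a link, that is, a disjoint union of circles in an
$n$--manifold $N$. The differentiable blow up $B_\gamma N\to N$ has fiber
$\R\p^{n-2}$ over each point of $\gamma$. Both parts of (\ref{main.thm}) are
reduced to the problem of undoing such a blow up algebraically. In dimension
3 the reduction uses \cite{BM92}. In dimension 4 it uses Kreck's stable
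classification \cite{Kre99} and an approximation result proved in section 4.

The blow down itself usually cannot be performed on a projective variety. We
show that it can be performed up to connected sums, provided that a single
fiber over each circle is algebraic in the following sense.
\end{say}

\begin{defn}\label{alg.defn}
Let $X$ be a smooth real variety. An embedded $\R\p^d\subset X(\R)$ is
called {\it algebraic} if it equals $\Sigma(\R)$, where
\begin{enumerate}
\item $\Sigma$ is a closed subvariety of a Zariski open set
$X^0\subset X$ containing $X(\R)$, and
\item $\Sigma$ is isomorphic over $\R$ to a Zariski open subset of $\p^d$
containing $\p^d(\R)$.
\end{enumerate}
\end{defn}

\begin{thm}\label{down.thm}
Let $N$ be a closed connected manifold of dimension $n\geq 3$ and
$\gamma\subset N$ a link. If $n$ is even, assume that every component of
$\gamma$ reverses the orientation. Let $X$ be a smooth quasi-projective
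rational variety such that $X(\R)\cong B_\gamma N$. Assume that over each
component of $\gamma$ some fiber of $B_\gamma N\to N$ is algebraic in $X$.

Then $N\ \#\ k(S^1\times\R\p^{n-1})$ is rational for some $k\geq 0$.
\end{thm}

\begin{say}[Second reduction step]{\ }

The proof of (\ref{down.thm}) is reduced to a toric computation. In section
2 we contract an algebraic fiber to a point of an affine variety. We have no
control over the degree of the fiber. Nonetheless, the resulting singularity
can be made equal to the one obtained by contracting the zero section of
$\OO(-a)\oplus\OO(-a-1)$ on $\p^{n-2}$, for a large odd number $a$.

This singularity has a second small modification, the antiflip, which
replaces $\p^{n-2}$ by a curve. The antiflip has two quotient singular
points. In section 3 we resolve them and compute the real points. The number
$a$ influences only the number of summands $S^1\times\R\p^{n-1}$. Since all
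modifications are projective over an affine variety, projectivity is never
lost.
\end{say}

\begin{rem}
We do not know whether the assumption on $H_1$ in (\ref{main.thm}.2) can be
removed. It is used in (\ref{flip.lem}) to reduce the fundamental group to
$\Z/2$. In dimensions at least 5 we have only (\ref{down.thm}) and the
examples of section 6. The proof gives no useful bound for the number of
summands.
\end{rem}

\begin{say}[Conventions]\label{conv.say}
Real varieties are quasi-projective, and rational means rational over $\R$.
For smooth projective varieties the number of connected components of the
real locus is a birational invariant \cite[3.4.12]{BCR98}. We use this as
follows. If $X$ is smooth and rational and $K\subset X(\R)$ is nonempty,
compact and open, then $K$ is the whole real locus of any smooth projective
compactification of $X$. Hence $K$ is a rational manifold.

Our reference for toric varieties is \cite{CLS11}.
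\end{say}

\section{Contracting Projective Spaces}

\begin{notation}\label{cone.not}
Set $d:=n-2\geq 1$. For $a\geq 1$ grade $\R[x_0,\dots,x_d,y_1,y_2]$ by
$$
\deg x_i=1,\qquad \deg y_1=-a,\qquad \deg y_2=-a-1,
$$
and let $C_a$ be the spectrum of its degree 0 part. The total degree of a
monomial in $y_1,y_2$ is called its {\it order}. The ring of $C_a$ is
generated by the monomials of order 1.

$C_a$ is a normal toric $n$--fold. It is obtained from the total space $V_a$
of $\OO_{\p^d}(-a)\oplus\OO_{\p^d}(-a-1)$ by contracting the zero section to
a point $0\in C_a$. The blow up of $0\in C_a$ equals the blow up of the zero
section of $V_a$.
\end{notation}

\begin{prop}\label{contr.prop}
Let $Y=\spec A$ be a smooth affine real $n$--fold and $\Sigma\subset Y$ a
closed subscheme with ideal $I$. Assume that $\Sigma$ is a disjoint union of
varieties $\Sigma_j=\p^d\setminus(p_j=0)$, where $p_j$ is a real form of
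degree $e_j>0$. Fix isomorphisms
$$
(I/I^2)|_{\Sigma_j}\cong\bigl(\OO(1)\oplus\OO(2)\bigr)|_{\Sigma_j}.
$$
Let $\nu$ be sufficiently large and set $a_j:=1+\nu e_j$. Then there are a
normal affine real variety $Z$ and a birational morphism $\pi:Y\to Z$ with
the following properties.
\begin{enumerate}
\item $\pi$ is an open embedding on $Y\setminus\Sigma$, and it contracts the
$\Sigma_j$ to distinct real points $o_j$.
\item There are isomorphisms
$\widehat{\OO}_{Z,o_j}\cong\widehat{\OO}_{C_{a_j},0}$.
\item Under these isomorphisms, $\pi^*:m_{o_j}/m_{o_j}^2\to (I/I^2)|_{\Sigma_j}$
is the map
$$
H^0\bigl(\p^d,\OO(a_j)\oplus\OO(a_j+1)\bigr)\to
H^0\bigl(\Sigma_j,\OO(1)\oplus\OO(2)\bigr),\quad s\mapsto s/p_j^{\nu}.
$$
\end{enumerate}
\end{prop}

Let $R_j$ be the ring of power series $\sum f_{kl}y_1^ky_2^l$ where
$f_{kl}\in\R[x,p_j^{-1}]$ is homogeneous of degree $k+2l$. Set
$R:=\prod R_j$. For $f\in R$ let $f^{(m)}$ be its part of order $m$. Let
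$\pole f^{(m)}$ be the least $k\geq 0$ such that, for every $j$, the $j$th
component of $f^{(m)}$ becomes a polynomial after multiplication by $p_j^k$.
The parts of order 0 and 1 of $R$ are identified with $A/I$ and $I/I^2$.

The key point is that $A$ can be expanded along $\Sigma$ with at most
linearly growing poles. This is a version of Eisenstein's theorem on
algebraic power series.

\begin{lem}\label{growth.lem}
There is a ring homomorphism $\phi:A\to R$, inducing the given
identifications of $A/I$ and $I/I^2$, such that for every $f\in A$ there is a
constant $c_f$ with
$$
\pole\phi(f)^{(m)}\leq c_f\,m\qquad\mbox{for every $m\geq 1$.}
$$
\end{lem}

Proof. Write $A=\R[t_1,\dots,t_r]/(g_1,\dots,g_s)$. We construct the vector
$\phi(t)=t^{(0)}+t^{(1)}+\cdots$ term by term. Since $\Sigma$ is smooth and
affine, there is a ring isomorphism $A/I^2\cong A/I\oplus I/I^2$. It defines
$t^{(0)}$ and $t^{(1)}$.

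For $m\geq 2$ the part of order $m$ of the equations $g(\phi(t))=0$ has the
form
$$
J\,t^{(m)}=-Q_m.
$$
Here $J$ is the Jacobian matrix of $g$ at $t^{(0)}$. Each entry of $Q_m$ is
a linear combination of terms
$$
(\partial^{\alpha}g_i)(t^{(0)})\cdot t_{i_1}^{(m_1)}\cdots t_{i_k}^{(m_k)}
\quad\mbox{where $k\geq 2$, $m_l\geq 1$ and $\textstyle\sum m_l=m$.}
$$
The system is solvable because $Y$ is smooth. The matrix $J$ has constant
rank, so there is a matrix $J'$ over $A/I$ with $JJ'J=J$. Thus we can take
$t^{(m)}:=-J'Q_m$.

Let $c$ bound the poles of the entries of $J'$, $t^{(0)}$, $t^{(1)}$ and of
all the $(\partial^\alpha g_i)(t^{(0)})$. We claim that
$\pole t^{(m)}\leq 2c(2m-1)$ for $m\geq 1$. This holds for $m=1$, and by
induction each term of $J'Q_m$ has a pole of order at most
$2c+2c(2m-k)\leq 2c(2m-1)$. If $f$ is a polynomial in $t$, it follows that
$\pole\phi(f)^{(m)}\leq c\deg f+4cm$.\qed
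\medskip

Proof of (\ref{contr.prop}). Each composite $A\to R_j$ induces an
isomorphism of $R_j$ with the completion of $A$ along $\Sigma_j$. So it is
injective, and we drop $\phi$ from the notation.

Let $R^{\nu}=\prod R_j^{\nu}\subset R$ be the subring defined by the
conditions $\pole f^{(m)}\leq\nu m$ for all $m\geq 0$. Using the variables
$y_l':=y_l/p_j^{\nu}$ we see that
$R_j^{\nu}=\widehat{\OO}_{C_{a_j},0}$. By (\ref{growth.lem}), any given
element of $I$ lies in $R^{\nu}$ for $\nu\gg 1$.

We also need elements of $I\cap R^{\nu}$ which generate the maximal ideal of
$R^{\nu}_j$. Their number grows with $\nu$, so they have to be chosen
uniformly. A monomial of order 1 in $R_j^{\nu}$ can be written as
$$
x^{\mu}y_l'=\bigl(x^{\mu_0}y_l\bigr)\cdot
\frac{x^{\mu_1}}{p_j}\cdots\frac{x^{\mu_\nu}}{p_j},
\qquad |\mu_0|=l,\quad |\mu_1|=\dots=|\mu_\nu|=e_j.
$$
The factors belong to a finite set which is independent of $\nu$. Extend
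them by zero to the other components of $\Sigma$. Lift each $x^{\mu_0}y_l$
to some $\eta\in I$ and each $x^{\mu_i}/p_j$ to some $\tau\in A$. By
(\ref{growth.lem}) there is a $c$, independent of $\nu$, such that
$$
\pole\eta^{(m)}\leq c(m-1)\quad (m\geq 1),\qquad
\pole\tau^{(m)}\leq 1+cm\quad (m\geq 0).
$$
Therefore, if $\nu\geq c$, then
$$
\pole(\eta\tau_1\cdots\tau_\nu)^{(m)}\leq\nu+c(m-1)\leq\nu m
\qquad (m\geq 1).
$$
So $\eta\tau_1\cdots\tau_\nu\in I\cap R^{\nu}$. Its part of order 1 is
$x^\mu y_l'$ in $R_j^\nu$ and zero in the other factors.

Let $h_i$ be generators of $I$. Let $B_0\subset A$ be the subalgebra
generated by the $h_i$, the $h_it_k$ and the above products. For $\nu\gg 1$
we have $B_0\subset R^{\nu}$. Since $B_0[h_i^{-1}]=A[h_i^{-1}]$, the rings
$B_0$ and $A$ have the same quotient field. Let $B$ be the normalization of
$B_0$ and set $Z:=\spec B$. The rings $A$ and $R_j^{\nu}$ are normal domains,
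hence $B\subset A$ and $B\subset R_j^{\nu}$. Thus $\pi:Y\to Z$ is an open
embedding on $Y\setminus\Sigma$, and it maps $\Sigma_j$ to a real point
$o_j$.

The homomorphism $\widehat{\OO}_{Z,o_j}\to R_j^{\nu}$ is onto modulo the
square of the maximal ideal, so it is onto. Its source is a domain since $Z$
is normal, and both rings have dimension $n$. Hence it is an isomorphism,
which proves (2) and (3). The products attached to $\Sigma_j$ generate the
maximal ideal at $o_j$, and they lie in the square of the maximal ideal at
$o_i$ for $i\neq j$. So the $o_j$ are distinct.\qed

\section{The Real Points of the Antiflip}

\begin{say}[A resolution of $C_a$]\label{res.say}{\ }

Let $a\geq 3$ be odd and set $w_j:=(j,j+1)\in\Z^2$. Let $u_0,\dots,u_d$ be
the standard basis of $\Z^{d+1}$. The lattice of the toric variety $C_a$ is
$$
\bigl(\Z^{d+1}\oplus\Z^2\bigr)/\Z(u_0+\dots+u_d-w_a),
$$
and its cone is spanned by the $u_i$, $(1,0)$ and $w_0=(0,1)$. Write
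$\langle u,w\rangle$ for the cone spanned by $u_0,\dots,u_d,w$.

The two cones $\langle u,(1,0)\rangle$ and $\langle u,w_0\rangle$ define a
small modification $C_a^-\to C_a$, the antiflip of $V_a\to C_a$. If
$2a>d$, then $K_{V_a}$ has positive degree on the lines in $\p^d$, so
$-K_{C_a^-}$ is relatively ample. In this case $C_a^-$ is the blow up of the
divisorial sheaf $\OO_{C_a}(-mK)$ for sufficiently divisible $m>0$.

Make a star subdivision of the first cone at $(1,1)$. Make star subdivisions
of the second one at $w_1,\dots,w_{a-1}$, in this order. Each new ray is in
the interior of a maximal simplicial cone. So each step is the blow up of an
ideal sheaf cosupported at a single real point. Denote the result by
$\Omega_a\to C_a$.

Let $T\to\A^2$ be the toric surface with rays
$$
(1,0),\ (1,1),\ w_a,\ w_{a-1},\ \dots,\ w_1,\ w_0.
$$
Any two consecutive vectors in this list form a basis of $\Z^2$. This shows
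that both $T$ and $\Omega_a$ are smooth. Let $D_j\subset T$ be the curve
corresponding to $w_j$. Then $(D_a^2)=-1$ and $(D_j^2)=-2$ for $0<j<a$.

Blowing up the curve in $\Omega_a$ which corresponds to the cone spanned by
$u_0,\dots,u_d$ inserts the ray $w_a$. The result is
$$
\widetilde\Omega_a=\bigl((\A^{d+1}\setminus\{0\})\times T\bigr)/{\mathbb G}_m,
$$
where ${\mathbb G}_m$ acts with the weights given in (\ref{cone.not}). The
morphism $\widetilde\Omega_a\to\Omega_a$ contracts $\p^d\times D_a$ onto
$D_a$.
\end{say}

Let $\gamma\subset N$ be a circle. Near a fiber $\R\p^d$, the blow up
$B_\gamma N$ is
$$
(S^d\times\R^2)/\bigl((x,y_1,y_2)\sim(-x,-y_1,y_2)\bigr),
$$
and the blow down is $(x,y_1,y_2)\mapsto(y_1x,y_2)$. For odd $a$ this
quotient is $V_a(\R)$. Away from the fibers over $0\in C_a$, the varieties
$V_a$ and $\Omega_a$ are the same. So we can replace a neighborhood of
$\R\p^d$ by the corresponding part of $\Omega_a(\R)$.

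\begin{lem}\label{top.lem}
Assume that $n$ is odd or that $\gamma$ reverses the orientation. Then the
above replacement turns $B_\gamma N$ into
$N\ \#\ \frac{a+1}{2}(S^1\times\R\p^{n-1})$.
\end{lem}

Proof. We use the following construction. Let $\Theta$ be a surface with a
Euclidean vector bundle $\xi$ of rank $d+1$. Mark some components of
$\partial\Theta$ with D and some others with P. Start with the sphere bundle
of $\xi$. Over a component marked D glue in the disc bundle. Over a component
marked P glue in the blow up of the disc bundle along its zero section. Call
the result $\Phi(\Theta)$.

A half disc whose diameter is marked D gives an $n$--ball. Hence a boundary
connected sum of surfaces along components marked D gives the connected sum
of the corresponding manifolds. We need three annuli.
\begin{enumerate}
\item One boundary circle is marked D and the other is unmarked. Then
$\Phi(\Theta)$ is a disc bundle over a circle, such as a tubular neighborhood
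of $\gamma$.
\item One is marked P and the other is unmarked. Then $\Phi(\Theta)$ is the
blow up of this disc bundle.
\item One is marked D and the other is marked P. Then $\Phi(\Theta)$ is the
$\R\p^{n-1}$--bundle $\p(\xi\oplus\R)$ over a circle. It is a product if
$\xi$ is orientable. It is also a product if $n$ is odd, since then
$PGL_n(\R)$ is connected.
\end{enumerate}

Let $\iota$ be the involution of $T$ given by $(y_1,y_2)\mapsto(-y_1,y_2)$.
Then
$$
\widetilde\Omega_a(\R)=\bigl(S^d\times T(\R)\bigr)/(-1,\iota).
$$
The involution $\iota$ is a reflection in the toric curves whose ray is
congruent to $(1,0)$ modulo 2. These are the birational transform of
$(y_1=0)$ and the $D_j$ with $j$ odd. They are every second curve in the
chain, so $\iota$ has no other fixed points.

The surface $T(\R)$ consists of four copies of its nonnegative part, which is
an unbounded polygon. The quotient $T(\R)/\iota$ consists of two copies,
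glued along every second side. Thus it is obtained from the half plane
$(y_1\geq 0)$ by removing $\frac{a+1}2$ open discs, whose boundaries are the
$D_j(\R)$ with $j$ odd. On its interior the double cover, acting by $\pm1$,
defines a vector bundle $\xi$ of rank $d+1$, and we extend $\xi$ to the
boundary. If all boundary components are marked P, then
$\Phi(T(\R)/\iota)=\widetilde\Omega_a(\R)$. Changing the mark of $D_a(\R)$
to D gives $\Omega_a(\R)$. The double cover is nontrivial along $D_j(\R)$ iff
$(D_j^2)$ is odd. So $\xi$ has monodromy $-1$ along $D_a(\R)$, and it is
trivial along the other new circles.

Now start with the annulus (2) which describes the blow up of a tubular
neighborhood of $\gamma$. The replacement turns it into a planar surface
$\Theta$ with one unmarked circle, one circle marked D and $\frac{a+1}2$
circles marked P. One of the latter comes from the original annulus. The sum
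of the values of $w_1(\xi)$ on all boundary circles is zero. So on this
circle $w_1(\xi)$ takes the value $\langle w_1(N),\gamma\rangle+d+1$, which
is zero modulo 2 if $n$ is even.

Cut $\Theta$ along disjoint arcs which begin and end on the circle marked D,
each enclosing one circle marked P. This expresses $\Theta$ as a boundary
connected sum of one annulus of type (1) and $\frac{a+1}2$ annuli of type
(3). The first restores the tubular neighborhood of $\gamma$, and each of the
others gives $S^1\times\R\p^{n-1}$.\qed

\begin{say}[Proof of (\ref{down.thm})]{\ }

Let $\Sigma_j$ be the subvarieties giving the algebraic fibers. We may remove
from $X$ any closed subset without real points. Thus we may assume that the
$\Sigma_j$ are closed and disjoint. The real points of a quasi-projective
variety lie in an affine open subset, so we may replace $X$ by an affine
variety $Y$. Let $I$ be the ideal of $\Sigma:=\bigcup\Sigma_j$.

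The coordinates $y_1,y_2$ used in (\ref{top.lem}) identify the conormal
bundle of $\Sigma_j(\R)$ with $\OO(1)\oplus\OO(2)$. By the
Stone--Weierstrass theorem, this identification can be approximated by an
algebraic homomorphism. After shrinking $Y$ again, the latter is an
isomorphism on $\Sigma_j$. Since $\Sigma_j$ is affine, it equals
$\p^d\setminus(p_j=0)$ for a real form $p_j$ without real zeros. We take
$p_j$ to be positive. Its degree is even.

Apply (\ref{contr.prop}). The numbers $a_j$ are odd, and we may assume that
they are large. By Artin's approximation theorem \cite[1.6]{Art68}, there
are isomorphisms of analytic germs $(Z,o_j)\cong(C_{a_j},0)$, defined over
$\R$, which agree with the formal ones modulo the squares of the maximal
ideals.

By (\ref{contr.prop}.3), the maximal ideal of $o_j$ generates $I$ near
$\Sigma_j$. So $\pi$ lifts to a morphism from the blow up of $\Sigma\subset Y$
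to the blow up of the points $o_j\in Z$. It is an open embedding on the
exceptional divisors, and it is \'etale along them. It is bijective on their
real points, since $p_j$ has no real zeros. This has two consequences.

First, the compact set $\pi(Y(\R))$ is open in $Z(\R)$. Second, we obtain a
diffeomorphism between neighborhoods of the exceptional divisors in the blow
up of $Y(\R)$ along $\Sigma_j(\R)$ and in the blow up of $V_{a_j}(\R)$ along
its zero section. On the exceptional divisor and on its normal bundle, it is
induced by the chosen identification of the conormal bundle, up to the
positive factor $p_j^{\nu}$. By the uniqueness of tubular neighborhoods, it
is isotopic to the identification used in (\ref{top.lem}).

The $o_j$ are isolated singular points of $Z$. Remove all other singular
points and blow up $\OO_Z(-mK_Z)$ for sufficiently divisible $m$. Over $o_j$
the result is analytically isomorphic to $C_{a_j}^-$. The remaining steps of
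(\ref{res.say}) blow up ideals of finite colength at real points, and such
analytic ideals are algebraic. We obtain a smooth quasi-projective rational
variety $X'\to Z$ which over a neighborhood of $o_j$ is analytically
isomorphic to $\Omega_{a_j}$.

The preimage of $\pi(Y(\R))$ in $X'(\R)$ is compact and open. By
(\ref{top.lem}), applied to each component of $\gamma$, it is diffeomorphic
to $N\ \#\ k(S^1\times\R\p^{n-1})$ where $k=\sum(a_j+1)/2$. This manifold is
rational by (\ref{conv.say}).\qed
\end{say}

\section{Projective Planes in Toric Fourfolds}

In dimension 3 the fibers in (\ref{down.thm}) are circles, and they can always
be made algebraic by an isotopy. The aim of this section is to prove the
analogous statement for projective planes in certain fourfolds.

\begin{notation}\label{toric.not}
Let $S$ be a complex toric surface obtained from $\p^2$ by $l-1$ blow ups,
and let $q\in S$ be a fixed point of the torus. The Weil restriction of $S$
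is a rational real fourfold with complexification $S\times\bar S$ and real
locus $S(\C)$. Let $Y$ be its blow up at the real point $q$. On a
nonorientable manifold, connected sum with $\C\p^2$ and with
$\overline{\C\p}^2$ give the same result. Hence
$$
Y(\R)\cong\R\p^4\ \#\ l\,\C\p^2.
$$

Let $\widetilde S\to S$ be the blow up of $q$, with exceptional curve $E$.
Denote the rays of $\widetilde S$ by $v_0,\dots,v_m$, where $v_0=v_1+v_2$
corresponds to $E$. We have the quotient presentation $\widetilde S=U/H$,
where $U\subset\C^{m+1}$ has coordinates $z_0,\dots,z_m$ and
$H\cong(\C^*)^{m-1}$.

The toric variety $Y_{\C}$ has homogeneous coordinates
$z_0,z_1,\dots,z_m,z_1',\dots,z_m'$. Its real points are given by $z_0\in\R$
and $z_i'=\bar z_i$. Thus $Y(\R)=U'/H'$ where
$$
U':=\{z\in U: z_0\in\R\},\qquad
H':=\{h\in H: h_0\in\R\}\cong\R^*\times(\C^*)^{m-2}.
$$
Forgetting the $z_i'$ gives a rational map
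$\psi:Y_{\C}\dashrightarrow\widetilde S$ which is defined at every point of
$Y(\R)$.
\end{notation}

\begin{prop}\label{approx.prop}
Let $F_1,\dots,F_r\subset Y(\R)$ be disjoint embedded real projective planes.
After a small isotopy of the $F_j$, there is a finite subset of
$Y(\R)\setminus\bigcup F_j$ such that every $F_j$ is algebraic in the blow up
of this subset.
\end{prop}

Proof. Every real or complex line bundle on $\R\p^2$ is associated to the
double cover $S^2\to\R\p^2$, so the same holds for principal $H'$--bundles.
Thus the embedding of $F_j$ lifts to a smooth map $z:S^2\to U'$ such that
$$
z_i(-x)=(-1)^{d_i}z_i(x),\qquad\mbox{where }\ \textstyle\sum d_iv_i=0.
$$
There is a relation among the $v_i$ with positive coefficients. Adding an
even multiple of it, we can make all the $d_i$ as large as we like.
Approximate $z_i$ in the $C^1$ topology by a form of degree $d_i$, with real
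coefficients for $i=0$ and complex coefficients for $i\geq1$. Let $z_i'$ be
the form with conjugate coefficients. These forms define a rational map
$G_j:\p^2\dashrightarrow Y$ over $\R$. It is defined at all real points, and
it embeds $\R\p^2$. We replace $F_j$ by $G_j(\R\p^2)$.

We now choose the forms to be general. Then no two of the $2m+1$ forms defining
$G_j$ have a common factor, and no three of them have a common zero. If
$x\in\p^2(\C)$ is not real, then the vector
$$
\bigl(z_0(x),z_1(x),\dots,z_m(x),z_1'(x),\dots,z_m'(x)\bigr)\in\C^{2m+1}
$$
can be varied arbitrarily, even if the values of the forms at a given real
point are kept fixed. By Sard's theorem, the following hold on the set of
nonreal points where the forms define $G_j$.
\begin{enumerate}
\item $G_j$ is transverse to $Y(\R)$.
\item The image of $G_j$ misses every $F_i$. (Here we use that $4+2<8$.)
\end{enumerate}
The finitely many remaining points are called base points. We claim that for
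general forms the following also holds.
\begin{enumerate}\setcounter{enumi}{2}
\item The total transform of a base point contains no real point of $Y$.
\end{enumerate}

At a base point $x$ exactly two forms vanish. They are not $z_i$ and $z_k'$
with $i,k\geq1$, since the corresponding divisors of $Y_{\C}$ meet. Replacing
$x$ by $\bar x$ if necessary, we may assume that no $z_i'$ vanishes at $x$.
Then $z_i(\bar x)\neq0$ for $i\geq1$, so $f:=\psi\circ G_j$ is defined at
$\bar x$.

Let $\Lambda\subset\widetilde S$ be the total transform of the point $z(x)$
under $\C^{m+1}\dashrightarrow\widetilde S$. The torus orbit of $z(x)$ has
codimension 2, hence $\dim\Lambda\leq1$. A real point $y$ in the total
transform of $x$ is also in the total transform of $\bar x$. Applying $\psi$
we obtain that
$$
f(\bar x)=\psi(y)\in\Lambda.
$$
We show that this is a nontrivial condition on
$z_1(\bar x),\dots,z_m(\bar x)$ when $z(x)$ is fixed. If $z_0(x)\neq0$, then
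$f(\bar x)$ runs through the open torus orbit of $\widetilde S$ and we are
done. If $z_0(x)=0$, then $f(\bar x)$ runs through the open orbit
$E^0\subset E$. A coordinate on $E^0$ is given by a Laurent monomial in
$z_1,\dots,z_m$. Only one of these variables vanishes at $z(x)$, so the
monomial has a well defined value in $\p^1$ there. Thus $\Lambda\cap E^0$ is
at most one point.

The pairs consisting of a choice of forms and a base point make up a set of
the same dimension as the space of forms. The pairs violating (3) make up a
semialgebraic subset of smaller dimension. This proves the claim.

Resolve $G_j$ to a morphism by blowing up over the base points, and let
$\Sigma_j\subset Y$ be its image. By (2) and (3), the fiber over a point of
$F_j$ is a single reduced point. So this morphism is a closed embedding over
a Zariski neighborhood of $F_j$. By (1) and (3), $\Sigma_j$ has only finitely
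many other real points, and by (2) they are outside $\bigcup F_i$. At such a
point every branch of $\Sigma_j$ is smooth, and its tangent plane contains no
nonzero real vector. After blowing up these points, the birational transform
of $\Sigma_j$ has real locus $F_j$. The subset where it is not identified
with an open subset of $\p^2$ is closed and has no real points. So $F_j$ is
algebraic.\qed

\section{Proof of the Main Theorem}

\begin{say}[Proof of (\ref{main.thm}.1)]\label{pf3.say}{\ }

We use two known results.
\begin{enumerate}
\item Every closed connected 3--manifold is obtained from $S^3$ by a finite
sequence of differentiable blow ups and blow downs whose centers are points
or circles \cite{BM92, Mik97}.
\item If $X$ is a smooth projective rational real threefold, then every knot
in $X(\R)$ is isotopic to the real locus of a smooth curve
$\p^1\cong C\subset X$. This is the approximation theorem of \cite{BK99}
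combined with general position; see \cite{Kol02, KM16}.
\end{enumerate}

Set $J:=S^1\times\R\p^2$. Say that $N$ is {\it stably realized} if
$N\ \#\ kJ$ is rational for some $k$. The sphere has this property, so by (1)
it is enough to show that each of the four operations preserves it. We always
form the connected sums away from the centers and the exceptional surfaces.

The blow up of a point is algebraic, and so is the blow up of a circle by
(2). If $B_\gamma N\ \#\ kJ$ is rational, then a fiber over $\gamma$ is
isotopic to an algebraic one by (2). Hence $N$ is stably realized by
(\ref{down.thm}), applied to $N\ \#\ kJ$.

It remains to blow down a point. The blow up of $\R\p^3$ along a line is an
$\R\p^2$--bundle over a circle, so it is $J$. If $N\ \#\ \R\p^3\ \#\ kJ$ is
rational, then blowing up a line in the summand $\R\p^3$ shows that
$N\ \#\ (k+1)J$ is rational.

Thus every $M$ is stably realized. Blowing up a point and then a line adds
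one more copy of $J$, so every larger $k$ also works.\qed
\end{say}

In dimension 4 we use the decomposition $\R\p^4=A_1\cup A_2$ where
$$
A_1:=(S^1\times D^3)/\pm1\qquad\mbox{and}\qquad A_2:=(D^2\times S^2)/\pm1.
$$
If a circle $\gamma$ in a 4--manifold $N$ reverses the orientation, then it
has a neighborhood diffeomorphic to $A_1$. Replacing it by $A_2$ gives a
manifold $N'$, the {\it flip} of $N$ along $\gamma$. The core of $A_2$ is a
projective plane $F\subset N'$. The blow up of $N'$ along $F$ is
$B_\gamma N$, with exceptional divisor $\R\p^1\times\R\p^2$.

\begin{lem}\label{flip.lem}
Let $N_0$ be a closed connected nonorientable 4--manifold whose orientation
cover has trivial first integral homology. Then, for some $b,l\geq1$, the
flip of $N_0\ \#\ b\C\p^2$ along a suitable link is diffeomorphic to
$\R\p^4\ \#\ l\,\C\p^2$.
\end{lem}

Proof. Removing a circle does not change the fundamental group of a
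4--manifold. The map $\pi_1(\partial A_2)\to\pi_1(A_2)$ is the surjection
$\Z\to\Z/2$. So a flip along $\gamma$ adds the relation $\gamma^2=1$.

Let $g_1,\dots,g_r$ generate the orientation preserving subgroup
$\pi^+\subset\pi_1(N_0)$ and pick $t\notin\pi^+$. Flip $N_0\ \#\ \C\p^2$
along disjoint circles representing $t$, the $tg_i$ and the $tg_ig_j$. Call
the result $N'$. In $\pi_1(N')$ the element $t$ is an involution which
conjugates $g_i$, $g_j$ and $g_ig_j$ to their inverses. Hence the $g_i$
commute. Since $\pi^+$ is perfect, its image is trivial. Thus
$\pi_1(N')=\Z/2$, and the generator reverses the orientation.

A flip adds $[\R\p^4]$ to the unoriented cobordism class. Using one more
circle representing $t$ if necessary, we arrange that $w_1^4[N']=1$. The
cobordism class of a 4--manifold is determined by $w_1^4$ and the parity of
the Euler characteristic. So $N'$ is cobordant to
$N'':=\R\p^4\ \#\ \epsilon\,\C\p^2$ for $\epsilon=1$ or $\epsilon=2$.

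For both $N'$ and $N''$, the classifying map of the stable normal bundle to
$BO$ is an isomorphism on $\pi_1$. It is onto on $\pi_2$ because of the
summand $\C\p^2$. By Kreck's stable classification
\cite[Theorem C and Theorem 2]{Kre99}, two cobordant closed 4--manifolds with
these properties become diffeomorphic after connected sum with suitable
numbers of copies of $S^2\times S^2$. Finally,
$$
(S^2\times S^2)\ \#\ \C\p^2\cong 2\C\p^2\ \#\ \overline{\C\p}^2,
$$
so on our nonorientable manifolds each $S^2\times S^2$ can be replaced by
$2\C\p^2$. The new summands can be added away from the copies of $A_2$.\qed

\begin{say}[Proof of (\ref{main.thm}.2)]{\ }

Set $N_0:=M$ if $M$ is nonorientable and $N_0:=M\ \#\ \R\p^4$ otherwise. In
the second case the orientation cover of $N_0$ is $M\ \#\ \overline M$. So
(\ref{flip.lem}) applies in both cases. It identifies the flip of
$N_0\ \#\ b\C\p^2$ along a link $\gamma$ with $Y(\R)$, where $Y$ is as in
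(\ref{toric.not}). Let $F_j\subset Y(\R)$ be the projective planes created by
the flips.

By (\ref{approx.prop}), the $F_j$ become algebraic after an isotopy and after
blowing up $s$ real points away from them, for some $s\geq 0$. The real locus
of the new variety is the flip along $\gamma$ of
$$
N:=N_0\ \#\ b\C\p^2\ \#\ s\R\p^4.
$$
Remove a closed set without real points so that the surfaces
$\Sigma_j\supset F_j$ of (\ref{alg.defn}) are closed and disjoint, and blow
them up. We obtain a smooth quasi-projective rational variety $X$ with
$X(\R)\cong B_\gamma N$.

A fiber of $B_\gamma N\to N$ over $\gamma$ is a section of the exceptional
divisor over some $F_j$. It is given by a line subbundle of the normal bundle
of $F_j$. Every real line bundle on $\R\p^2$ is algebraic. So by the
Stone--Weierstrass theorem this subbundle can be approximated by an algebraic
one, defined on a Zariski neighborhood of $F_j$ in $\Sigma_j$. Thus over each
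component of $\gamma$ a fiber is isotopic to an algebraic one. By
(\ref{down.thm}), the manifold $N\ \#\ c(S^1\times\R\p^3)$ is rational for
some $c$.\qed
\end{say}

\section{Examples}

The topology of the real points of a smooth toric variety depends only on the
combinatorics of the fan and on the rays modulo 2. This is why the size of
$a$ did little harm in section 3. The same observation gives summands of
rational manifolds in every dimension.

\begin{exmp}\label{small.exmp}
Let $P$ be a simple polytope of dimension $n\geq2$. Attach a vector
$\lambda_i\in\Z^n$ to each facet so that the $n$ vectors at every vertex form
a basis. The reductions modulo 2 define a closed manifold $M$, glued from
$2^n$ copies of $P$. It is a {\it small cover} in the sense of \cite{DJ91}.
We claim that $M\ \#\ M'$ is homeomorphic to a rational manifold for some
closed $M'$.

It is enough to find integer vectors $v_i\equiv\lambda_i \pmod 2$, with
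directions close to the normals of the facets, such that the vectors along
every face of positive dimension extend to a basis of $\Z^n$. Indeed, the
$v_i$ are then the normals of a polytope combinatorially equivalent to $P$.
The corresponding projective toric variety has only isolated singularities.
All its cones have odd index, so its real locus is homeomorphic to $M$. A
resolution which is an isomorphism over the smooth locus changes the real
locus only inside finitely many balls.

Let $s$ be the number of faces of $P$. Let $D$ be an even number such that
$\sum p^{-2}<1/s$, the sum being over all primes not dividing $D$. We choose
the $v_i\equiv\lambda_i \pmod D$ one at a time. At each step we need the
images of $v_i$ to be primitive in at most $s$ quotient lattices, each of
rank at least 2. These images are not divisible by any prime dividing $D$.
For each lattice, the vectors in $\lambda_i+D\Z^n$ whose image is divisible
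by some other prime have density at most $\sum p^{-2}$ in any open cone. So a
suitable $v_i$ exists in every open cone.
\end{exmp}

\begin{exmp}
Let $P$ be the 120--cell. Its facets can be colored with 5 colors so that
adjacent facets have different colors. Attach the vectors $e_1,\dots,e_4$ and
$e_1+\dots+e_4$ to the colors. Since $P$ can be realized as a right angled
hyperbolic polytope, $M$ is a closed hyperbolic 4--manifold
\cite{DJ91, GS03}. It is not rational by the theorem of Viterbo and
Eliashberg. By (\ref{small.exmp}), it is topologically a summand of a
rational manifold.
\end{exmp}

\begin{exmp}
Let $P$ be the $n$--dimensional permutohedron. Its facets correspond to the
proper nonempty subsets $\omega\subset\{0,\dots,n\}$. Attach $e_{|\omega|}$
to the facet $\omega$. Then $M$ is Tomei's manifold of isospectral
tridiagonal matrices. It is orientable and aspherical \cite{Tom84}, and it
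has positive simplicial volume \cite{Gai13}. So for every $n\geq2$ some
rational $n$--manifold has a topological summand with these properties.
\end{exmp}

\end{document}
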